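\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[On rationality of fields of invariants]{On rationality of fields of invariants of homogeneous forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use natural frames to prove that the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$, $n\geq 4$, is rational whenever $d$ is prime to $n$ and either $d\geq 9n+2$, or $d$ is even and $d\geq 280$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

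Our question is suggested by the work \cite{LY} of Valentin Lychagin and Valeriy Yumaguzhin. They classify differential operators and their symbols by one principle: a general object carries a natural frame, and its components in this frame generate its invariants. We study a question that \cite{LY} does not consider, namely whether the generators can be chosen without any relations.

Let $K_{n,d}$ be the field of rational $\GL_n$-invariants of forms of degree $d$ in $n$ variables. It is the function field of the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$. Whether this field is purely transcendental is a classical problem of invariant theory, see the surveys \cite{Dol}, \cite{Bo}.

For binary forms the answer is positive, by the work of Pavel Katsylo and Fedor Bogomolov \cite{K1}, \cite{BK}.

For ternary forms, infinite series of degrees were treated by Nicholas Shepherd-Barron \cite{SB} and by Katsylo \cite{K2}. Christian B\"ohning and Hans-Christian Graf von Bothmer \cite{BB} proved rationality for all large $d$, and with Jakob Kr\"oker \cite{BBK} they reduced the exceptions to a short list.

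For $n\geq 4$ much less is known. The case of cubic surfaces is classical. If $d$ is prime to $n$, then $K_{n,d}$ becomes rational after adding independent variables, and their number was estimated in \cite{BBB}. As far as we know, there was no $n\geq 4$ for which rationality itself had been proved for infinitely many $d$.

We prove (Theorem \ref{main}) that for every $n\geq 4$ the field $K_{n,d}$ is rational for all $d\geq 9n+2$ prime to $n$. For even degrees we get a bound that does not depend on $n$: it suffices that $d\geq 280$ be prime to $n$.

The proof has three steps.

The first step is the choice of a frame. The frame of \cite{LY} is built from the $3$-jet of a form at a point, and so it depends on this point. We take instead the frame of a covariant of the form, which is itself a form of small degree $m$. Then $K_{n,d}$ is the function field of the variety of forms whose frame is the standard one.

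The second step is to solve the equations of this variety. We arrange that they are linear along an osculating space of the variety of $d$-th powers. This device is the method of covariants of \cite{SB}, developed for ternary forms in \cite{BB}, \cite{BBK}. The rank of the resulting linear system is the rank of a family of jets at one point.

The third step, which is the new one, is the construction of covariants for which this rank is maximal, for arbitrary $n$. In \cite{BB}, \cite{BBK} the rank is verified with a computer. We choose the covariants so that the jets can be computed by hand. For even degrees we exclude cancellations by using squares of determinants, an idea known from the work of Peter B\"urgisser, Matthias Christandl and Christian Ikenmeyer on plethysms \cite{BCI}.

We do not solve the problem for all pairs $(n,d)$. Small degrees, and degrees that are not prime to $n$, remain outside our results.

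\section{Homogeneous forms}

\subsection{Notations}

Let $k$ be a field of characteristic zero, and let $E$ be a vector space over $k$ with basis $y_1,\dots,y_n$, where $n\geq 3$. Determinants of $n$ vectors are taken in this basis.

We write $S^d$ for the $d$-th symmetric power of $E$. Its elements are the forms of degree $d$ on $E^*$, and it is spanned by the powers $c^d$, $c\in E$. We put $G=\PGL(E)$ and
\[
K_{n,d}=k(\PP S^d)^G=k(S^d)^{\GL(E)}.
\]
A field is called \textit{rational} if it is purely transcendental over $k$.

\subsection{Jets}

For a nonzero vector $x\in E$ and $0\leq j\leq d$ put
\[
L_j(x)=x^{d-j}\cdot S^j\subset S^d .
\]
The derivative of the map $c\mapsto c^d$ at $x$ along vectors $v_1,\dots,v_i$, $i\leq d$, is a nonzero multiple of $x^{d-i}v_1\cdots v_i$. Hence $L_j(x)$ is spanned by the derivatives of order $\leq j$ of this map at $x$.

Let $T:S^d\rightarrow W$ be a linear map, and let $P(c)=T(c^d)$. Then $T(L_j(x))$ is spanned by the derivatives of order $\leq j$ of $P$ at $x$. In other words, \textit{the dimension of $T(L_j(x))$ is the rank of the family of $j$-jets at $x$ of the components of $P$}. We denote by $r_j(T)$ the maximum of this dimension over all $x$.

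\begin{lemma}\label{growth}
Let $k=\mathbb{C}$ and $j<d$. If $r_j(T)<\operatorname{rank}T$, then $r_{j+1}(T)>r_j(T)$.
\end{lemma}

\begin{proof}
Suppose that $r_{j+1}(T)=r_j(T)$. On a small ball in $E$ the spaces $T(L_j(x))$ and $T(L_{j+1}(x))$ have this dimension, and so they coincide. They form a subbundle of the trivial bundle with fibre $W$, and its sections are preserved by differentiation. Therefore the subbundle is constant. Its fibre contains $P(x)$ for all $x$ in the ball, hence for all $x\in E$. So the fibre is the image of $T$, and $r_j(T)=\operatorname{rank}T$.
\end{proof}

\subsection{Covariants}

By a \textit{covariant of type} $(d,m)$ we mean a polynomial map
\[
F:E^{s+1}\rightarrow S^m,\qquad s\geq 1,
\]
which is symmetric, is homogeneous of degree $d$ in each argument, and satisfies
\[
F(ga_0,\dots,ga_s)=(\det g)^b\, gF(a_0,\dots,a_s)
\]
for some integer $b$ and all $g\in\GL(E)$.

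There is a unique symmetric multilinear map $\widetilde F:(S^d)^{s+1}\rightarrow S^m$ with $\widetilde F(a_0^d,\dots,a_s^d)=F(a_0,\dots,a_s)$. For $f,h\in S^d$ put
\[
\Phi(f)=\widetilde F(f,\dots,f),\qquad T_f(h)=\widetilde F(h,f,\dots,f).
\]
The differential of $\Phi$ at $f$ is $(s+1)T_f$. If $\Phi\neq0$, it defines a $G$-equivariant rational map $\varphi:\PP S^d\dashrightarrow \PP S^m$.

The \textit{depth} of $F$ is its order of vanishing along the diagonal $a_0=a_1$.

If the depth is positive, then $F$ vanishes whenever two arguments coincide. So for a sum of $s$ powers $f=z_1^d+\dots+z_s^d$ we have
\begin{equation}\label{powers}
\Phi(f)=0,\qquad T_f(c^d)=s!\,F(c,z_1,\dots,z_s).
\end{equation}

If the depth exceeds $2j$, then all derivatives of $F$ of order $\leq j$ in $a_0$ and $\leq j$ in $a_1$ vanish at $a_0=a_1=x$. This means that $\widetilde F$ vanishes whenever two of its arguments lie in $L_j(x)$. Consequently
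\begin{equation}\label{affine}
\Phi(f+\ell)=\Phi(f)+(s+1)T_f(\ell),\qquad T_{f+\ell}(\ell')=T_f(\ell')
\end{equation}
for all $f\in S^d$ and $\ell,\ell'\in L_j(x)$.

\begin{definition}
A covariant $F$ of type $(d,m)$ is \emph{admissible} if, for some $j\leq d$, its depth exceeds $2j$ and $T_f(L_j(x))=S^m$ for some $f$ and $x$.
\end{definition}

The last condition says that some minor, which is a polynomial in $(f,x)$, is not identically zero. All covariants constructed below have rational coefficients. Their admissibility may therefore be checked over $\mathbb{C}$, and then it holds over every $k$.

\section{Natural frames}

\subsection{Frames of forms}

We identify $G$ with the variety of projective frames of $E$. A \textit{natural frame} on $\PP S^m$ is a $G$-equivariant rational map $\PP S^m\dashrightarrow G$, where $G$ acts on itself by left translations.

We need two known facts.

\begin{itemize}
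\item[(a)] If $n\geq 3$, $m\geq 3$ and $(n,m)\neq(3,3)$, then a general point of $\PP S^m$ has trivial stabilizer in $G$, see \cite{MM}, \cite{Po}.

\item[(b)] Let a linear algebraic group $H$ act on a geometrically irreducible $k$-variety with trivial stabilizers at general points. Then some dense invariant open subset is an $H$-torsor over a variety whose function field is the field of invariants, see \cite{BF}, \cite{CTS}.
\end{itemize}

The next statement is the usual proof of stable rationality, written in terms of frames.

\begin{proposition}\label{frame}
Let $m\geq 3$ be prime to $n$. Then a dense invariant open subset of $\PP S^m$ is equivariantly isomorphic to $G\times\Sigma$, where $G$ acts trivially on $\Sigma$ and $k(\Sigma)=K_{n,m}$. In particular, $\PP S^m$ has a natural frame, and $K_{n,m}$ becomes rational after adding $n^2-1$ independent variables.
\end{proposition}

\begin{proof}
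As $m$ is prime to $n$, the group $\SL(E)$ acts faithfully on $S^m$. Let $H\subset\GL(S^m)$ be generated by $\SL(E)$ and the scalars. The quotient of $H$ by the scalars is $G$, and there is an exact sequence
\[
1\rightarrow \SL(E)\rightarrow H\rightarrow \mathbb{G}_{\mathrm m}\rightarrow 1 .
\]
Torsors under $\SL(E)$ and under $\mathbb{G}_{\mathrm m}$ over any field are trivial by Hilbert's Theorem 90. So the same holds for $H$.

By (a), a general point of $S^m$ has trivial stabilizer in $H$. The torsor given by (b) is trivial over the generic point of its base. Hence a dense invariant open subset of $S^m$ is equivariantly isomorphic to $H\times\Sigma$. Dividing by the scalars, we get the first statement. The last one follows because $G$ is a rational variety of dimension $n^2-1$.
\end{proof}

\subsection{Forms in the natural frame}

Let $m$ be as in Proposition \ref{frame}, and let $\varphi:\PP S^d\dashrightarrow\PP S^m$ be a dominant equivariant map. We assign to a form $f$ of degree $d$ the natural frame of $\varphi(f)$.

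Let $O\subset\PP S^d$ be the invariant open set on which $\varphi$ is defined and takes values in $G\times\Sigma$. The frame is an equivariant morphism $\nu:O\rightarrow G$. Put $\Sigma'=\nu^{-1}(1)$. Then
\[
O\longrightarrow G\times\Sigma',\qquad f\longmapsto \left(\nu(f),\,\nu(f)^{-1}f\right),
\]
is an equivariant isomorphism. Thus $k(\Sigma')=K_{n,d}$: as in \cite{LY}, the invariants of a form are generated by its components in its own frame.

\begin{proposition}\label{descent}
Suppose that $k(\PP S^d)$ is purely transcendental of degree $N$ over $\varphi^*k(\PP S^m)$. Then $K_{n,d}$ is purely transcendental of degree $N$ over $\varphi^*K_{n,m}$.
\end{proposition}

\begin{proof}
By assumption there is a birational map
\[
(\varphi,\tau):G\times\Sigma'\dashrightarrow (G\times\Sigma)\times\mathbb{A}^N .
\]
The map $\tau$ need not be invariant. But $(\varphi,\tau)$ commutes with the projections to $G$, by the definition of $\nu$, and it restricts to an isomorphism of dense open subsets.

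The set $G(k)$ is dense in $G$. So the fibres over some $g\in G(k)$ meet these open subsets. Restriction to these fibres is a birational map $\Sigma'\dashrightarrow\Sigma\times\mathbb{A}^N$. By equivariance, its first component is the map induced by $\varphi$.
\end{proof}

\subsection{Admissible covariants and rationality}

Let now $F$ be an admissible covariant of type $(d,m)$, and let $j,f,x$ be as in the definition. Choose a subspace $L\subset L_j(x)$ that $T_f$ maps isomorphically onto $S^m$, and a complement $U$ of $L$ in $S^d$. Assume that $d>m$, so that
\[
N=\dim U=\dim S^d-\dim S^m>0 .
\]

By the second equality in (\ref{affine}), the map $T_u:L\rightarrow S^m$ is invertible when $u$ is the component of $f$ in $U$. Hence it is invertible for general $u\in U$. Its determinant is homogeneous in $u$. So it is invertible also for general $u$ in an affine hyperplane $U_1\subset U$ not containing $0$.

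The set $U_1+L$ is an affine chart of $\PP S^d$. By the first equality in (\ref{affine}), the map
\[
U_1+L\longrightarrow U_1\times S^m,\qquad u+\ell\longmapsto\left(u,\ \Phi(u)+(s+1)T_u(\ell)\right),
\]
has second component $\Phi(u+\ell)$, and it is birational. Also $S^m$ is birational to $\PP S^m\times\mathbb{A}^1$ over $\PP S^m$. Therefore $\varphi$ is dominant, and $k(\PP S^d)$ is purely transcendental of degree $N$ over $\varphi^*k(\PP S^m)$.

This leads to the following criterion.

\begin{theorem}\label{criterion}
Let $m\geq 3$ be prime to $n$, and let $d\geq m+3$. If there is an admissible covariant of type $(d,m)$, then $K_{n,d}$ is rational.
\end{theorem}

\begin{proof}
By Proposition \ref{descent}, the field $K_{n,d}$ is obtained from $K_{n,m}$ by adding $N$ independent variables. By Proposition \ref{frame}, it remains to check that $N\geq n^2-1$.

The difference $\dim S^{i+1}-\dim S^i$ is the number of monomials of degree $i+1$ in $n-1$ variables. For $i\geq1$ it is at least $n(n-1)/2$. Hence $N\geq 3n(n-1)/2\geq n^2-1$.
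\end{proof}

\section{Forms of high degree}

In this section and the next one, admissibility is checked over $\mathbb{C}$.

\subsection{Covariants of $n+1$ vectors}

For vectors $a_0,\dots,a_n\in E$ put
\[
D_i=(-1)^i\det(a_0,\dots,a_{i-1},a_{i+1},\dots,a_n).
\]
Suppose that
\begin{equation}\label{dtm}
d=nt+m,\qquad t\geq1,\qquad m\geq 3,\qquad t\equiv d \pmod 2,
\end{equation}
and define
\begin{equation}\label{first}
F(a_0,\dots,a_n)=(D_0D_1\cdots D_n)^t\,\sum_{i=0}^n (D_ia_i)^m\in S^m .
\end{equation}

The product $D_0\cdots D_n$ has degree $n$ in each argument, and each vector $D_ia_i$ has degree one in each argument. So $F$ has degree $d$ in each argument.

A transposition of two arguments permutes the $D_i$ accordingly and changes all their signs. It multiplies $F$ by $(-1)^{(n+1)t+m}=(-1)^{d+t}=1$. Thus $F$ is a covariant of type $(d,m)$.

The determinants $D_2,\dots,D_n$ vanish for $a_0=a_1$. Hence the depth of $F$ is at least $(n-1)t$.

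\subsection{Fermat forms}

Let $f_0=y_1^d+\dots+y_n^d$ and $c=\sum c_iy_i$. For the vectors $(c,y_1,\dots,y_n)$ we have $D_0=1$ and $D_i=-c_i$. So (\ref{powers}) gives
\begin{equation}\label{fermat}
T_{f_0}(c^d)=\pm\, n!\,(c_1\cdots c_n)^t\Big[\Big(\sum_i c_iy_i\Big)^m+(-1)^m\sum_i c_i^my_i^m\Big].
\end{equation}

The coefficient of a monomial $y^\alpha$ in the square brackets is a constant multiple of $c^\alpha$. The constant is nonzero, except when $m$ is odd and $y^\alpha$ is one of the powers $y_i^m$.

Take $x=y_1+\dots+y_n$. A polynomial of degree $m$ is determined by its $m$-jet at $x$, so the $m$-jets of the monomials $c^\alpha$ are linearly independent. They stay independent after multiplication by $(c_1\cdots c_n)^t$, which does not vanish at $x$. Therefore
\begin{equation}\label{image}
T_{f_0}(L_m(x))=
\begin{cases}
S^m, & m \text{ even},\\
W_0, & m \text{ odd}.
\end{cases}
\end{equation}
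Here $W_0$ is the span of the monomials other than $y_1^m,\dots,y_n^m$. It consists of the forms vanishing on the basis of $E^*$ dual to $y_1,\dots,y_n$, and it has codimension $n$.

\begin{proposition}\label{high}
Assume \emph{(\ref{dtm})}. Put $j=m$ if $m$ is even, and $j=m+n$ if $m$ is odd. If $(n-1)t>2j$, then the covariant \emph{(\ref{first})} is admissible.
\end{proposition}

\begin{proof}
We have $j\leq d$, and the depth exceeds $2j$. For even $m$ the statement follows from (\ref{image}). Let $m$ be odd.

We first show that $\Phi$ is dominant. The closure $Z$ of its image is a $\GL(E)$-invariant cone. By (\ref{powers}) we have $\Phi(f_0)=0$. So for every $h\in S^d$ the cone $Z$ contains
\[
\lim_{\varepsilon\rightarrow0}\varepsilon^{-1}\Phi(f_0+\varepsilon h)=(n+1)T_{f_0}(h).
\]
Thus $Z\supset W_0$. A general form of degree $m$ is irreducible, so its zeros do not lie in a hyperplane, and it vanishes on some basis of $E^*$. Hence it is equivalent to an element of $W_0$, and $Z=S^m$.

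It follows that $T_f$ is surjective for general $f$. By (\ref{image}) and semicontinuity of rank, a general $f$ also satisfies $r_m(T_f)\geq\dim S^m-n$. Applying Lemma \ref{growth} at most $n$ times, we get $r_{m+n}(T_f)=\dim S^m$.
\end{proof}

\subsection{Example: Curves, surfaces and threefolds}

Proposition \ref{high} and Theorem \ref{criterion} give rationality of $K_{n,d}$ in the following cases.

\begin{center}
\begin{tabular}{c|c|l}
$n$ & $m$ & degrees $d$\\ \hline
3 & 4 & $d\equiv1 \pmod 3$, $d\geq19$\\
3 & 8 & $d\equiv2 \pmod 3$, $d\geq35$\\ \hline
4 & 3 & $d\equiv7 \pmod 8$, $d\geq23$\\
4 & 5 & $d\equiv1 \pmod 8$, $d\geq33$\\
4 & 7 & $d\equiv3 \pmod 8$, $d\geq43$\\
4 & 9 & $d\equiv5 \pmod 8$, $d\geq45$\\ \hline
5 & 4 & $d\equiv4 \pmod 5$, $d\geq19$\\
5 & 6 & $d\equiv1 \pmod 5$, $d\geq26$\\
5 & 8 & $d\equiv3 \pmod 5$, $d\geq33$\\
5 & 12 & $d\equiv2 \pmod 5$, $d\geq47$
\end{tabular}
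\end{center}

The first two lines are known \cite{BB}, \cite{BBK}. The covariants used there also contain the factor $(D_0D_1D_2D_3)^t$. It is the power sum in (\ref{first}) that makes the Fermat form a sufficient test.

\section{Forms of even degree}

The covariant (\ref{first}) exists only for $d>n$. To reach degrees that are small compared with $n$, we use more vectors.

In this section $d=2\delta$ is prime to $n$, and $\delta\geq140$. In particular, $n$ is odd. Choose $s$ with
\[
2n\leq s+1\leq 3n-1,\qquad (s+1)\delta\equiv2\pmod n,
\]
and put $\beta=\left((s+1)\delta-2\right)/n$. This integer is at least $2\delta-2/n$, so $\beta\geq2\delta$.

\subsection{Blocks}

A \textit{block} is a subset of $\{0,1,\dots,s\}$ with $n$ elements.

\begin{lemma}\label{blocks}
There is a list of $\beta$ blocks, with repetitions allowed, such that:
\begin{enumerate}
\item the index $0$ lies in $\delta-2$ blocks, and every other index lies in $\delta$ blocks;
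\item every pair $\{0,i\}$ lies in at least $5$ blocks, and $\{0,1\}$ lies in exactly $5$;
\item every pair of nonzero indices lies in at least $8$ blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $J=\{2,\dots,s\}$ has between $2n-2$ and $3n-3$ elements.

Split $J$ into six parts with at most $(n-1)/2$ elements each. For each of the $15$ pairs of parts, choose a block in $\{1\}\cup J$ that contains $1$ and both parts. Take each of these blocks $8$ times.

Next split $J$ into three parts with at most $n-1$ elements each. For each part, choose a block in $\{0\}\cup J$ that contains $0$ and this part. Choose one more block, containing $0$ and $1$. Take each of these four blocks $5$ times.

We now have $140$ blocks, which satisfy (2) and (3). Let $\delta_i$ be the number of further occurrences of $i$ required by (1). Then
\[
\delta_0=\delta-22,\qquad \delta_1=\delta-125,\qquad 0\leq\delta_i\leq\delta .
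\]
With $\beta'=\beta-140\geq 2\delta-140$ we have
\[
\sum_i\delta_i=n\beta',\qquad \delta_i\leq\beta',\qquad \delta_0+\delta_1\leq\beta'.
\]

Write the word consisting of $\delta_0$ letters $0$, then $\delta_1$ letters $1$, and so on. Divide its letters into $\beta'$ groups according to their positions modulo $\beta'$. Each group has $n$ letters. They are distinct because $\delta_i\leq\beta'$, and they do not include both $0$ and $1$ because $\delta_0+\delta_1\leq\beta'$. These groups complete the list.
\end{proof}

\subsection{Quartic covariants}

Taking the product over the blocks $I$ of this list, put
\begin{align*}
B(a_0,\dots,a_s)&=\prod_I\det(a_i:i\in I)^2,\\
A(a_0,\dots,a_s)&=\sum_{\sigma}B(a_0,a_{\sigma(1)},\dots,a_{\sigma(s)}),
\end{align*}
where $\sigma$ runs over the permutations of $1,\dots,s$.

The polynomial $A$ has degree $d-4$ in $a_0$. It is symmetric in the other arguments and has degree $d$ in each of them. By Lemma \ref{blocks}, it vanishes to order at least $10$ along $a_0=a_i$, and to order at least $16$ along $a_i=a_l$ for distinct nonzero $i,l$. Therefore
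\begin{equation}\label{second}
F(a_0,\dots,a_s)=\sum_{i=0}^sA(a_i,a_0,\dots,a_{i-1},a_{i+1},\dots,a_s)\,a_i^4
\end{equation}
is a covariant of type $(d,4)$ and of depth at least $10$.

\subsection{Sums of powers}

Choose real vectors $z_1=y_1,z_2,\dots,z_s$, any $n$ of which are linearly independent. Write $z'=(z_2,\dots,z_s)$ and $f=z_1^d+\dots+z_s^d$. We study $T_f(c^d)$ near the point $z_1$, putting
\[
c=y_1+\varepsilon v,\qquad v=v_2y_2+\dots+v_ny_n .
\]
Below, $O(\varepsilon^p)$ denotes a polynomial in $(\varepsilon,v)$ divisible by $\varepsilon^p$.

In the terms of $F(c,y_1,z')$ with $i\geq2$, both $c$ and $y_1$ are among the last $s$ arguments of $A$. Hence
\begin{equation}\label{twoterms}
F(c,y_1,z')=A(c,y_1,z')\,c^4+A(y_1,c,z')\,y_1^4+O(\varepsilon^{16}).
\end{equation}

Expand $A(u+w,u,z')$ in powers of $w$. There are no terms of degree less than $10$. Let $\Gamma(u,w)$ be the part of degree $10$, and put $\gamma(v)=\Gamma(y_1,v)$. Taking $(u,w)=(y_1,\varepsilon v)$ and then $(u,w)=(c,-\varepsilon v)$, we find
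\begin{equation}\label{leading}
\begin{aligned}
A(c,y_1,z')&=\varepsilon^{10}\gamma(v)+O(\varepsilon^{11}),\\
A(y_1,c,z')&=\varepsilon^{10}\gamma(v)+O(\varepsilon^{11}).
\end{aligned}
\end{equation}

\begin{lemma}\label{nonzero}
The polynomial $\gamma$ is not zero.
\end{lemma}

\begin{proof}
Each summand of $A(c,y_1,z')$ is the square of a real polynomial divisible by $\varepsilon^5$. So $\gamma$ is a sum of squares of real polynomials, and it suffices to find one nonzero square.

Take the summand $B(c,y_1,z')$. Exactly five blocks contain both $0$ and $1$. Each of them gives a determinant $\varepsilon\det(v,y_1,\dots)$, where the dots stand for $n-2$ distinct vectors from $z'$. This is $\varepsilon$ times a nonzero linear function of $v$.

For $\varepsilon=0$, every other block gives the determinant of $n$ distinct vectors $z_i$, which is nonzero. Hence the coefficient of $\varepsilon^{10}$ in $B(c,y_1,z')$ is not zero.
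\end{proof}

\begin{proposition}\label{even}
The covariant \emph{(\ref{second})} is admissible.
\end{proposition}

\begin{proof}
We take $j=4$. The depth exceeds $2j=8$.

For a multi-index $\alpha=(\alpha_2,\dots,\alpha_n)$ with $|\alpha|\leq4$, let $p_\alpha(\varepsilon,v)$ be the coefficient of the monomial $y_1^{4-|\alpha|}y_2^{\alpha_2}\cdots y_n^{\alpha_n}$ in $F(c,y_1,z')$. Since $10+|\alpha|<16$, formulas (\ref{twoterms}) and (\ref{leading}) give
\[
p_\alpha(\varepsilon,v)=\varepsilon^{10+|\alpha|}\left(C_\alpha\,\gamma(v)\,v^\alpha+O(\varepsilon)\right).
\]
Here $C_0=2$, and $C_\alpha$ is a multinomial coefficient for $\alpha\neq0$.

By Lemma \ref{nonzero} there is a point $v^0$ with $\gamma(v^0)\neq0$. The $4$-jets at $v^0$ of the functions $\gamma(v)v^\alpha$, $|\alpha|\leq4$, are linearly independent. So the same is true for the functions $p_\alpha(\varepsilon,\cdot\,)$ when $\varepsilon\neq0$ is small.

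Thus the $4$-jets of the components of $c\mapsto F(c,y_1,z')$ at $x=y_1+\varepsilon v^0$ are linearly independent, even after restriction to the hyperplane $c_1=1$. By (\ref{powers}), this means that $T_f(L_4(x))=S^4$.
\end{proof}

\section{Rationality of moduli spaces}

It remains to combine the two constructions with the criterion.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero, let $n\geq4$, and let $d$ be prime to $n$. Assume that one of the following conditions holds:
\begin{enumerate}
\item $d\geq 9n+2$;
\item $d$ is even and $d\geq280$.
\end{enumerate}
Then $K_{n,d}$ is purely transcendental over $k$. Equivalently, the moduli space of smooth hypersurfaces of degree $d$ in $\PP^{n-1}$, up to projective equivalence, is rational over $k$.
\end{theorem}

\begin{proof}
In case (2) the number $n$ is odd, so $m=4$ is prime to $n$. The statement follows from Proposition \ref{even} and Theorem \ref{criterion}.

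Consider case (1). As $t$ runs over the integers of the same parity as $d$, the number $m=d-nt$ runs over a residue class modulo $2n$. Choose $t$ so that $3\leq m\leq2n+2$. Then $m$ is prime to $n$.

If $n$ is odd, then $m$ is even. We have $nt\geq 9n+2-(2n+2)$, so $t\geq7$ and
\[
(n-1)t\geq7n-7>4n+4\geq2m .
\]

If $n$ is even, then $d$, $t$ and $m$ are odd, and $m\leq2n+1$. We have $nt>7n$, so $t\geq9$ and
\[
(n-1)t\geq9n-9>6n+2\geq2(m+n).
\]

In both cases Proposition \ref{high} gives an admissible covariant of type $(d,m)$. Since $d-m=nt\geq3$, Theorem \ref{criterion} applies.
\end{proof}

\begin{corollary}
The following moduli spaces are rational over $\mathbb{Q}$:
\begin{enumerate}
\item surfaces in $\PP^3$ of any odd degree $d\geq39$;
\item threefolds in $\PP^4$ of any degree $d\geq47$ not divisible by $5$;
\item hypersurfaces of degree $512$ in any projective space of even dimension at least $4$.
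\end{enumerate}
\end{corollary}

\begin{remark}
For $k=\mathbb{R}$, the field $K_{n,d}$ is the field of rational invariants of principal symbols of scalar differential operators of order $d$ in dimension $n$. Under the assumptions of Theorem \ref{main} it is generated by exactly
\[
\binom{n+d-1}{d}-n^2
\]
invariants. This number is the codimension of a regular orbit found in \cite{LY}.
\end{remark}

\begin{remark}
The assumption that $d$ is prime to $n$ gives us the natural frame of Proposition \ref{frame}, and we have no substitute for it. When $n$ divides $d$, rationality of $K_{n,d}$ would imply stable rationality of the field of invariants of pairs of $n\times n$ matrices. That is a separate long-standing problem, see \cite{CTS}.
\end{remark}

\end{document}
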